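\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2cm]{geometry}

\let\subset\subseteq
\let\eps\varepsilon
\def\tower{\mathsf{tow}}
\def\E{\mathbb{E}}
\def\dist{\mathrm{dist}}
\def\fiso{\mathrm{fi}}
\def\val{\mathrm{val}}
\def\err{\mathrm{err}}
\def\rej{\mathrm{rej}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{construction}[theorem]{Construction}

\title[Fractional isomorphism and tolerant testing]{A tower bound for fractional isomorphism\\ and a polynomial bound for tolerant testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
It is known that two graphs of the same order $n$ are fractionally isomorphic if and only if every tree has the same density in both. We prove a stability version: if small trees have nearly the same densities, then the graphs can be made fractionally isomorphic by changing $\eps n^2$ edges. The accuracy required is a tower of height $\Theta(\eps^{-2})$, and so is the query complexity of testing fractional isomorphism. That is, the tower which Garbe and Hladk\'y found in the degree relaxation of the Regularity Lemma is inherent in fractional isomorphism itself.

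We also remove the Regularity Lemma from two related statements. Tree densities control the cut-norm version of fractional isomorphism with elementary bounds. And if a property of graphs, or of $k$-uniform hypergraphs, is testable with $q$ queries, then the distance to it can be estimated with $\mathrm{poly}(q/\eps)$ queries. This is the Fischer--Newman theorem with a polynomial loss.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Regularity Lemma}
Szemer\'edi's Regularity Lemma~\cite{Sz} splits every graph into a bounded number of clusters, most pairs of which look random. The bound is given by the \emph{tower function}, where $\tower(x)=1$ for $x<1$ and $\tower(x+1)=2^{\tower(x)}$ for $x\ge0$. Gowers~\cite{Go} proved that a tower is necessary, Moshkovitz and Shapira~\cite{MS} shortened his argument, and Fox and Lov\'asz~\cite{FL} found the order of the height for one version of the lemma. Garbe and Hladk\'y~\cite{GH} showed that the tower survives a drastic relaxation. They only ask that most pairs of clusters be \emph{$\eps$-degular}, meaning that most vertices on each side have nearly the same degree, and they still obtain a lower bound of $\tower(\Omega(\eps^{-1/3}))$.

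All these results concern a tool. They leave open whether the theorems proved with the tool need the tower. We answer this question in two settings, fractional isomorphism and distance estimation, and the answers are opposite.

\subsection{Degularity versus fractional isomorphism}
We identify a graph with its adjacency matrix. A vertex partition $C_1\sqcup\ldots\sqcup C_m$ is \emph{equitable} if for all $i,j$ every vertex of $C_i$ has the same number $d_{ij}$ of neighbours in $C_j$. This is the error-free form of degularity. Graphs $G$ and $H$ are \emph{fractionally isomorphic} if they have equitable partitions with the same parameters $|C_i|$ and $d_{ij}$. Equivalently, colour refinement does not distinguish them, or $GS=SH$ for some doubly stochastic matrix $S$~\cite{Ti,RSU}. The work of Hladk\'y and Hng~\cite{HH} on this notion is the main example in~\cite{GH} of an argument which needs degularity only.

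For an $n$-vertex graph $G$ let $t(T,G)=\hom(T,G)/n^{v(T)}$. By a theorem of Dvo\v{r}\'ak~\cite{Dv}, see also~\cite{DGR}, two $n$-vertex graphs are fractionally isomorphic if and only if $t(T,G)=t(T,H)$ for every tree $T$. We ask what follows when these equalities hold only approximately. For graphs on the same vertex set let $\dist(G,G')=|E(G)\triangle E(G')|/n^2$, and put
\[
\fiso(G,H):=\min\{\dist(G,G')+\dist(H,H')\::\:\text{$G'$ and $H'$ are fractionally isomorphic}\}\;.
\]
Let $F(\eps)$ be the least $K$ with the following property: for all large $n$, any two $n$-vertex graphs with $|t(T,G)-t(T,H)|\le 1/K$ for all trees $T$ on at most $K$ vertices satisfy $\fiso(G,H)\le\eps$.

\subsection{Main results: The stability of fractional isomorphism and the cost of tolerance}
Our first main result shows that $F(\eps)$ is finite and determines the order of its tower height.

\begin{theorem}\label{thm:main}
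We have $F(\eps)=\tower(\Theta(\eps^{-2}))$. The lower bound holds even if the densities of all graphs on at most $K$ vertices, and not only of trees, are assumed to differ by at most $1/K$.
\end{theorem}

The tower disappears if we are content with an approximate solution of $GS=SH$. For an $n\times n$ matrix $A$ we use the following version of the cut norm, in which $u$ and $v$ are independent uniform indices:
\[
\|A\|:=\max_{f,g:[n]\to[-1,1]}\big|\E_{u,v}A(u,v)f(u)g(v)\big|=\max_{g:[n]\to[-1,1]}\E_u\big|\E_vA(u,v)g(v)\big|\;.
\]
B\"oker~\cite{Bo} proved by compactness that tree densities control $\min_S\|GS-SH\|$. We make this quantitative.

\begin{theorem}\label{thm:cut}
For $\eps\in(0,1)$ there is $K=2^{O(\eps^{-4})}$ such that the following holds. If $G$ and $H$ have the same order and $|t(T,G)-t(T,H)|\le 2^{-K}$ for all trees $T$ on at most $K$ vertices, then $\|GS-SH\|\le\eps$ for some doubly stochastic matrix $S$.
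\end{theorem}

Theorem~\ref{thm:cut} is proved by copying a partition from one graph to another one with similar statistics. The same kind of step underlies the theorem of Fischer and Newman~\cite{FN} that every testable graph property is estimable. Here an \emph{$\eps$-tester} distinguishes, with probability $2/3$, inputs having the property from inputs at distance more than $\eps$ from it, while an \emph{estimator} approximates the distance. The proof in~\cite{FN} uses regularity and has a tower-type loss, and it has been asked whether the loss can be made polynomial; see~\cite{GKS}. The best bounds we know of are due to Gishboliner, Kushnir and Shapira~\cite{GKS}, whose loss is doubly exponential in general and exponential for hereditary properties. For $k$-uniform hypergraphs (\emph{$k$-graphs}), Joos, Kim, K\"uhn and Osthus~\cite{JKKO} proved the analogous theorem by hypergraph regularity.

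Our second main result says that copying costs only a polynomial, in every uniformity. Let $V$ be a finite set, let $k\ge0$ and $L\ge1$, and let $\Gamma$ be a set of at most $2^L$ labels. A \emph{labelling} of $S\subset V$ gives a label to each subset of $S$ with at most $k$ elements. A \emph{payoff} of order $q\ge\max(k,1)$ assigns an arbitrary number $f(Q,c)\in[0,1]$ to each $q$-set $Q\subset V$ and each labelling $c$ of $Q$. For $|S|\ge q$ let
\[
\val_f(S):=\max_{c}\;\E_{Q}\,f(Q,c|_Q)\;,
\]
where $c$ runs over the labellings of $S$ and $Q$ is a uniform $q$-subset of $S$.

\begin{theorem}\label{thm:sample}
For every $k$ there is $C_k$ such that the following holds. If $\eps\in(0,1)$ and $(2qL/\eps)^{C_k}\le s\le|V|$, then a uniform $s$-subset $S\subset V$ satisfies $|\val_f(S)-\val_f(V)|\le\eps$ with probability at least $1-\eps$.
\end{theorem}

The case $k=1$ is the known subsampling theorem for dense constraint satisfaction problems~\cite{AFKK,AIM}. The point of Theorem~\ref{thm:sample} is that the variables may sit on edges and hyperedges.

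\begin{corollary}\label{cor:est}
Fix $k\ge2$ and let $\eps\in(0,\frac13)$. If a property of $n$-vertex $k$-graphs has an $\eps$-tester with $q$ queries, then the distance to it can be estimated within $3\eps$ with $(q/\eps)^{O_k(1)}$ queries.
\end{corollary}

Distances in Corollary~\ref{cor:est} are fractions of $\binom nk$. The property is assumed to be nonempty and invariant under isomorphism. The tester may be adaptive and may have two-sided error.

\subsubsection*{About the proofs}
The lower bound in Theorem~\ref{thm:main} uses the nested, exponentially growing levels of~\cite{Go}. As in~\cite{GH}, each level is one-sided so that degrees can detect it. As in~\cite{FL}, the weights follow a stopped random walk. The new ingredient is the following rigidity property, whose error does not accumulate over the levels:
\begin{enumerate}
\item[$(\heartsuit)$] After arbitrary $\eps n^2$ edge changes, every equitable partition, however many cells it has, still separates vertices of different types outside one small exceptional set.
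\end{enumerate}
The upper bounds in Theorems~\ref{thm:main} and~\ref{thm:cut} are energy increments in the manner of~\cite{Sz} and~\cite{FK}. We run them on random colourings whose statistics are linear combinations of tree densities, so that one run serves both graphs.

For Theorem~\ref{thm:sample} we reveal the labels around a few random vertices, which makes the labels of the $k$-sets nearly independent. This way of conditioning is familiar from correlation rounding~\cite{RT}. What was revealed is then stored in the labels of smaller sets. This lowers $k$ by one and enlarges $L$ only polynomially.

\subsubsection*{Structure of the paper}
Section~\ref{sec:lower} gives the lower bound in Theorem~\ref{thm:main}. Section~\ref{sec:upper} gives the upper bound and Theorem~\ref{thm:cut}. Theorem~\ref{thm:sample} is proved in Section~\ref{sec:sample}, which is independent of the other two. In Sections~\ref{ssec:est} and~\ref{ssec:testfi} we derive the consequences for property testing. We do not know whether the exponential size of the trees in Theorem~\ref{thm:cut} is necessary, and we have not optimized $C_k$.

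\subsection{Testing versus estimating}\label{ssec:est}
We deduce Corollary~\ref{cor:est} in a more general form. Let $\mathcal Q$ be a nonempty isomorphism-invariant property of $b$-colourings of the $k$-subsets of an $n$-set $V$. Declare some of the colours to be edges, so that each colouring $c$ determines a $k$-graph $G_c$, and let $\mathcal P=\{G_c:c\in\mathcal Q\}$. We claim that if $\mathcal Q$ has an $\eps$-tester with $q$ queries, then the distance to $\mathcal P$ can be estimated within $3\eps$ with $(q\log(2b)/\eps)^{O_k(1)}$ queries. Corollary~\ref{cor:est} is the case $b=2$ and $\mathcal Q=\mathcal P$. For larger $b$ this makes the passage from nondeterministic to deterministic testing, due to Lov\'asz and Vesztergombi~\cite{LV}, polynomial.

Repeat the tester until it errs with probability at most $\eps$. As in~\cite{GT}, run it on a randomly permuted input. It can then be simulated from the colours inside a uniform set $Q$ of $q'=O(kq\log(1/\eps))$ vertices. Let $\rej(c|_Q)$ be its probability of rejecting, given $Q$, and let $\rej(c)=\E_Q\rej(c|_Q)$. For an input $k$-graph $G$ let
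\[
f(Q,c):=1-\tfrac12\big(\text{the fraction of $k$-subsets of $Q$ on which $G_c$ and $G$ differ}\big)-\tfrac12\rej(c|_Q)\;.
\]
Then $2-2\val_f(V)$ is the minimum over $c$ of the distance from $G$ to $G_c$ plus $\rej(c)$. If $x$ is the distance from $G$ to $\mathcal P$, this minimum lies in $[x-\eps,x+\eps]$. Indeed, for the upper bound take the best $c\in\mathcal Q$. For the lower bound, either $\rej(c)\ge1-\eps$, or $c$ is within $\eps$ of $\mathcal Q$ and hence $G_c$ is within $\eps$ of $\mathcal P$.

Now $\val_f(S)$ can be computed from $G[S]$. By Theorem~\ref{thm:sample}, with probability at least $1-\eps$ the number $2-2\val_f(S)$ is within $3\eps$ of $x$. If $n$ is smaller than $q'$ or than the required $s$, we read all of $G$.

\subsection{Testing fractional isomorphism}\label{ssec:testfi}
Consider algorithms with query access to two large $n$-vertex graphs, which must distinguish $\fiso(G,H)=0$ from $\fiso(G,H)>\eps$. Their optimal query complexity is $\tower(\Theta(\eps^{-2}))$.

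For the upper bound, estimate the densities of all trees on at most $K=F(\eps)$ vertices within $1/(5K)$ and compare them. For the lower bound, Section~\ref{ssec:mainproof} gives graphs with $\fiso(G,H)>\eps$ and $\|G-H\|\le1/\tower(\Omega(\eps^{-2}))$. Let the first input be $G$ and the second a randomly permuted copy of $G$ or of $H$. With $q$ queries one sees at most $2q$ uniformly random vertices of the second graph. By the Counting Lemma~\cite{Lo}, the distributions of what is seen are at total variation distance at most $2^{O(q^2)}\|G-H\|+o(1)$. Hence $q\ge\tower(\Omega(\eps^{-2}))$, even when $G$ is known in advance.

\section{Proof of Theorem~\ref{thm:main}: The lower bound}\label{sec:lower}
Fix $\theta=1/200$ and $\beta=\theta/100$. For a large integer $\ell$ set
\[
\alpha=\frac1{200\ell}\;,\qquad s=200\ell^2\;,\qquad \eps=\frac{\beta\alpha}{400}\;.
\]
Thus $s\alpha^2=\theta$ and $s=\Theta(\eps^{-2})$. It suffices to treat these values of $\eps$. The notation $o(1)$ refers to $n\to\infty$ with $\ell$ fixed.

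\subsection{Separating codes}
The following codes play the role of the separators of~\cite{GH}.

\begin{lemma}\label{lem:code}
For every sufficiently large finite set $\Omega$ there is $\Lambda\subset\{-1,1\}^\Omega$ of size $2^{\lfloor|\Omega|/10\rfloor}$ such that
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} distinct elements of $\Lambda$ differ in at least $|\Omega|/4$ coordinates, and
\item\label{C2} the coordinates of a uniform element of $\Lambda$ have mean zero and are pairwise independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d=\lfloor|\Omega|/10\rfloor$ and choose independent uniform vectors $a_w\in\mathbb F_2^d$ for $w\in\Omega$. Let $\Lambda$ consist of the words $((-1)^{\langle z,a_w\rangle})_{w\in\Omega}$ with $z\in\mathbb F_2^d$. By Hoeffding's inequality, the probability that some two distinct $z$ give words at distance less than $|\Omega|/4$ is at most $2^de^{-|\Omega|/8}$. Property~\ref{C2} holds when the $a_w$ are distinct and nonzero, which fails with probability at most $|\Omega|^22^{-d}$. Both bounds tend to zero.
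\end{proof}

\subsection{Construction}
Let $\Omega_{-1}$ be a one-point set and let $\Omega_0=\Lambda_0=[N]$. For $r\in[s]$ let $\Lambda_r\subset\{-1,1\}^{\Omega_{r-1}}$ be given by Lemma~\ref{lem:code}, and put $\Omega_r=\Omega_{r-2}\times\Lambda_r$. Since $|\Omega_r|\ge2^{\lfloor|\Omega_{r-1}|/10\rfloor}$, we can fix the absolute constant $N$ so that
\begin{equation}\label{eq:growth}
|\Omega_r|\ge4|\Omega_{r-1}|\;,\qquad|\Omega_r|\ge\tower(r)\;,\qquad\sum_{r=1}^s\frac{100|\Omega_{r-1}|}{|\Omega_r|^{1/2}}\le\frac\beta4\;.
\end{equation}

Let $n$ be a large multiple of $2|\Omega_{s-1}||\Omega_s|$ and split an $n$-set $V$ into two \emph{sides} $X$ and $Y$ of equal size. The side $X$ \emph{owns} the odd levels in $\{0,\ldots,s\}$ and $Y$ owns the even ones. A vertex $u$ has a label $u_r\in\Lambda_r$ for every level $r$ owned by its side, and within a side all lists of labels occur equally often. The \emph{type} of $u$ is its side together with its labels. If its side owns $r$, we write $u_{\le r}\in\Omega_r$ for the list of its labels up to level $r$.

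\begin{construction}\label{constr}
Define symmetric matrices $M_0,\ldots,M_s$ on $V$ as follows. Let $M_0(u,v)=\frac12+\beta\frac{u_0+v_0}{2N}$ for $u,v\in Y$, and $M_0(u,v)=\frac12$ otherwise. For $r\in[s]$, if $u$ lies on the side which owns $r$, $v$ lies on the other side, and $M_{r-1}(u,v)\notin\{0,1\}$, let
\[
M_r(u,v)=M_r(v,u)=M_{r-1}(u,v)+\alpha\cdot u_r(v_{\le r-1})\;.
\]
All other entries of $M_r$ equal those of $M_{r-1}$. Put $W=M_s$.
\end{construction}

The entry $M_r(u,v)$ depends only on the sides and on the labels of levels at most $r$. Since $1/(2\alpha)$ is an integer, all entries lie in $[0,1]$. For uniform $x\in X$ and $y\in Y$, property~\ref{C2} shows that $(M_r(x,y))_r$ is a simple random walk with steps $\pm\alpha$, started at $\frac12$ and stopped at $0$ and $1$. Azuma's inequality gives
\begin{equation}\label{eq:stop}
\Pr[W(x,y)\in\{0,1\}]\le2e^{-1/(8\theta)}=2e^{-25}\;.
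\end{equation}
Write $\langle A,B\rangle=\E_{u,v\in V}A(u,v)B(u,v)$ and $\|A\|_2^2=\langle A,A\rangle$. Half of all pairs join the two sides, and the steps of the walk are orthogonal. With~\eqref{eq:stop} this yields
\begin{equation}\label{eq:var}
0.49\,\theta\le\|W-\tfrac12\|_2^2\le0.51\,\theta\qquad\text{and}\qquad\|M_{s/4}-\tfrac12\|_2^2\le0.13\,\theta\;.
\end{equation}

\begin{observation}\label{obs:tail}
For $0\le r\le s$ we have $\|W-M_r\|\le\alpha|\Omega_r|^{-1/2}$.
\end{observation}
\begin{proof}
Let $j\in[s]$, let $A$ be the side which owns $j$ and let $B$ be the other side. Fix $g:B\to[-1,1]$. For $u\in A$ we have
\[
\E_{v\in B}(M_j-M_{j-1})(u,v)g(v)=\alpha\,\E_{w\in\Omega_{j-1}}u_j(w)b(u,w)\;,
\]
where $|b(u,w)|\le1$ and $b(u,w)$ depends on $u$ only through its labels below level $j$. By~\ref{C2}, the mean square of this expression over $u\in A$ is at most $\alpha^2/|\Omega_{j-1}|$. The blocks $A\times B$ and $B\times A$ each contain a quarter of all pairs, so $\|M_j-M_{j-1}\|\le\frac\alpha2|\Omega_{j-1}|^{-1/2}$. Sum over $j>r$ and use~\eqref{eq:growth}.
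\end{proof}

Sample a graph $G$ on $V$ by including each pair $uv$ independently with probability $W(u,v)$. Sample $H$ in the same way from $M_{s/4}$. By Hoeffding's inequality and a union bound over $f,g\in\{-1,1\}^V$, we may fix outcomes with $\|G-W\|=o(1)$ and $\|H-M_{s/4}\|=o(1)$. For large $n$, Observation~\ref{obs:tail} then gives
\begin{equation}\label{eq:tail}
\|G-M_r\|\le2\alpha|\Omega_r|^{-1/2}\quad(0\le r\le s)\qquad\text{and}\qquad\|G-H\|\le|\Omega_{s/4}|^{-1/2}\;.
\end{equation}

\subsection{Rigidity of equitable partitions}
The next lemma is the precise form of~$(\heartsuit)$.

\begin{lemma}\label{lem:rigid}
Suppose that $\dist(G,G')\le\eps$, and consider any equitable partition of $G'$. There is $U\subset V$ with $|V\setminus U|\le\beta n$ such that any two vertices of $U$ in the same cell have the same type.
\end{lemma}
\begin{proof}
We construct sets $U_0\supseteq U_1\supseteq\ldots\supseteq U_s$, each missing at most $\beta n$ vertices, such that two vertices of $U_r$ in the same cell lie on the same side and have the same labels up to level $r$. Then $U=U_s$ is as required.

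To obtain $U_0$, remove from $V$ every vertex $u$ for which
\begin{enumerate}[label=(\roman*)]
\item\label{heavy} more than $\alpha n/50$ pairs containing $u$ lie in $E(G)\triangle E(G')$, or
\item\label{lazy} $W(u,v)\in\{0,1\}$ for more than $n/40$ vertices $v$ on the other side, or
\item\label{degree} $|\E_v(G-M_0)(u,v)|>\beta/(20N)$.
\end{enumerate}
By Markov's inequality, \eqref{eq:stop} and~\eqref{eq:tail}, the three proportions are at most $100\eps/\alpha$, $40e^{-25}$ and $40\alpha N/\beta$. For large $\ell$ each is at most $\beta/4$.

The average $\E_vM_0(u,v)$ equals $\frac12$ for $u\in X$ and $\frac12+\beta\frac{2u_0+N+1}{8N}$ for $u\in Y$. Distinct values of it differ by at least $\beta/(4N)$. For $u\in U_0$ and large $\ell$, the number $\deg_{G'}(u)/n$ is within $\beta/(10N)$ of this average. Vertices in one cell have equal degrees in $G'$, so $U_0$ has the desired property.

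Let $r\in[s]$ and suppose that $U_{r-1}$ is defined. Let $A$ be the side which owns $r$ and let $B$ be the other side. For $w\in\Omega_{r-1}$ let $Z_w$ be the union of the cells that contain a vertex $v\in U_{r-1}\cap B$ with $v_{\le r-1}=w$. By the property of $U_{r-1}$, the sets $Z_w$ are disjoint. Define
\[
\err(u):=\sum_{w\in\Omega_{r-1}}\big|\E_v(G-M_r)(u,v)\mathbf 1_{Z_w}(v)\big|\;,\qquad U_r:=\{u\in U_{r-1}:\err(u)\le\alpha/50\}\;.
\]
By~\eqref{eq:tail} we have $\E_u\err(u)\le2\alpha|\Omega_{r-1}||\Omega_r|^{-1/2}$. By Markov's inequality and~\eqref{eq:growth}, these steps remove at most $\beta n/4$ vertices over all levels together. So $|V\setminus U_r|\le\beta n$.

Suppose for a contradiction that $u,u'\in U_r\cap A$ lie in the same cell and $u_r\ne u'_r$. The function
\[
\psi:=\sum_{w\in\Omega_{r-1}}\frac{u_r(w)-u'_r(w)}2\,\mathbf 1_{Z_w}
\]
takes values in $\{-1,0,1\}$ and is constant on cells. Since the partition is equitable, $\E_vG'(u,v)\psi(v)=\E_vG'(u',v)\psi(v)$. Replace $G'$ by $G$ using~\ref{heavy}, and then $G$ by $M_r$ using the bound on $\err$. With $\Delta(v):=M_r(u,v)-M_r(u',v)$ we get
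\begin{equation}\label{eq:small}
|\E_v\Delta(v)\psi(v)|\le4\alpha/50\;.
\end{equation}

On the other hand, $u$ and $u'$ agree below level $r$, so $M_{r-1}(u,\cdot)=M_{r-1}(u',\cdot)$. Hence $|\Delta|\le2\alpha$, and $\Delta$ vanishes on $A$. For $v\in U_{r-1}\cap B$ the product $\Delta(v)\psi(v)$ is nonnegative. For such $v$ it equals $2\alpha$ whenever $u_r(v_{\le r-1})\ne u'_r(v_{\le r-1})$ and $W(u,v)\notin\{0,1\}$. By~\ref{C1} and~\ref{lazy}, at least $n/8-n/40=n/10$ vertices of $B$ satisfy these two conditions. At most $\beta n$ vertices lie outside $U_{r-1}$, so
\[
\E_v\Delta(v)\psi(v)\ge2\alpha\big(\tfrac1{10}-2\beta\big)>\alpha/10\;.
\]
This contradicts~\eqref{eq:small}.
\end{proof}

\subsection{Main proof}\label{ssec:mainproof}
Let $K=\lfloor|\Omega_{s/4}|^{1/6}\rfloor$, so that $K\ge\tower(\Omega(\eps^{-2}))$. The Counting Lemma~\cite{Lo} says that $|t(T,G)-t(T,H)|\le e(T)\|G-H\|$ for every graph $T$. By~\eqref{eq:tail}, the densities of all graphs on at most $K$ vertices differ by at most $1/K$. It remains to prove that $\fiso(G,H)>\eps$.

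Suppose that $G'$ and $H'$ are fractionally isomorphic, with $\dist(G,G')\le\eps$ and $\dist(H,H')\le\eps$. Let $(C_i)$ and $(D_i)$ be equitable partitions of $G'$ and $H'$ with the same parameters, and let $U$ be given by Lemma~\ref{lem:rigid}. Choose $z_i\in C_i$, taking $z_i\in U$ whenever possible. Let $\Phi=W-\frac12$. Let $\Phi_G$ equal $\Phi(z_i,z_j)$ on $C_i\times C_j$, and let $\Phi_H$ equal $\Phi(z_i,z_j)$ on $D_i\times D_j$. As the parameters agree,
\begin{equation}\label{eq:same}
\langle G'-\tfrac12,\Phi_G\rangle=\langle H'-\tfrac12,\Phi_H\rangle\qquad\text{and}\qquad\|\Phi_G\|_2=\|\Phi_H\|_2\;.
\end{equation}
The number of distinct rows of each of $\Phi$, $\Phi_G$ and $\Phi_H$ is at most the number of types, which does not depend on $n$. Hence $\langle G-W,\Phi\rangle=o(1)$ and $\langle H-M_{s/4},\Phi_H\rangle=o(1)$.

The matrices $\Phi_G$ and $\Phi$ are bounded by $\frac12$ and agree on $U\times U$. So~\eqref{eq:var} gives
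\[
\langle G'-\tfrac12,\Phi_G\rangle\ge\langle G-\tfrac12,\Phi\rangle-\eps-\beta\ge0.48\,\theta-\eps-o(1)\;,
\]
and also $\|\Phi_H\|_2^2=\|\Phi_G\|_2^2\le0.51\,\theta+\beta/2$. By~\eqref{eq:var} and the Cauchy--Schwarz inequality,
\[
\langle H'-\tfrac12,\Phi_H\rangle\le\langle M_{s/4}-\tfrac12,\Phi_H\rangle+\eps+o(1)\le0.26\,\theta+\eps+o(1)\;.
\]
Since $\eps<\theta/100$, this contradicts~\eqref{eq:same}. The lower bound in Theorem~\ref{thm:main} follows.\qed

\section{Proofs of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:cut}}\label{sec:upper}
\subsection{Probes}
A \emph{random colouring} of a graph $G$ assigns to each vertex $u$ a probability distribution $\varphi_u$ on a finite set $\Gamma$. Throughout this section, $u$ is a uniform vertex, $c$ is drawn from $\varphi_u$, and $(u',c')$ is an independent copy of $(u,c)$. For $i,j\in\Gamma$ and $J\subset\Gamma$ put
\[
\mu(i)=\Pr[c=i]\;,\qquad w(i,j)=\E[G(u,u')\mathbf 1_{c=i}\mathbf 1_{c'=j}]\;,\qquad p(u,J)=\E[G(u,u')\mathbf 1_{c'\in J}\mid u]\;.
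\]
Write $p(u,j)=p(u,\{j\})$ and $d(i,j)=w(i,j)/(\mu(i)\mu(j))$, where $0/0=0$. The \emph{energy} of the colouring is $\E\, d(c,c')^2\in[0,1]$.

To \emph{probe} $J$ means to append one bit to the colour. Given $u$, the bit is independent of $c$ and equals~$1$ with probability $p(u,J)$. Probing does not decrease the energy, because $d(c,c')=\E[G(u,u')\mid c,c']$. A sequence of probes, started from a single colour, is specified by the sets $J$ alone. So the same sequence can be run on two graphs.

\begin{lemma}\label{lem:transfer}
Run the same $r$ probes on $G$ and $H$. If $|t(T,G)-t(T,H)|\le\eta\,2^{-2^{r+3}}$ for all trees $T$ on at most $2^{r+1}$ vertices, then
\begin{equation}\label{eq:transfer}
\sum_i|\mu^G(i)-\mu^H(i)|\le\eta\qquad\text{and}\qquad\sum_{i,j}|w^G(i,j)-w^H(i,j)|\le\eta\;.
\end{equation}
\end{lemma}
\begin{proof}
For a rooted tree $T$ let $t(T,u)$ be the probability that a random map $V(T)\to V(G)$ which sends the root to $u$ is a homomorphism. Multiplying two such functions glues the trees at their roots. Passing to $\E_vG(u,v)t(T,v)$ attaches a new root.

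We claim that after $r$ probes each $\varphi_u(i)$ is a linear combination of functions $t(T,u)$ with $v(T)\le2^r$. Moreover, the coefficients do not depend on the graph, and their absolute values sum to at most $\kappa_r:=2^{2^{r+1}-r-2}$. This is clear for $r=0$. A probe multiplies $\varphi_u(i)$ by $p(u,J)$ or by $1-p(u,J)$, where $p(u,J)=\sum_{j\in J}\E_vG(u,v)\varphi_v(j)$. The bound on the order of the trees doubles, and the new sum of coefficients is at most $\kappa_r(1+2^r\kappa_r)\le\kappa_{r+1}$. This proves the claim.

Hence each $\mu(i)$ and each $w(i,j)$ is a fixed combination of densities of trees on at most $2^{r+1}$ vertices, with sum of coefficients at most $\kappa_r^2$. There are $2^r$ colours, and $4^r\kappa_r^2\le2^{2^{r+3}}$.
\end{proof}

\subsection{The cut-norm version}
\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $\eta=\eps/7$. We probe $G$ and $H$ simultaneously until both satisfy
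\begin{equation}\label{eq:weak}
\E\big|p(u,J)-\E[p(u,J)\mid c]\big|\le\eta\qquad\text{for every $J\subset\Gamma$}\;.
\end{equation}
Suppose that~\eqref{eq:weak} fails for $J$ in one of the graphs, say $G$, and probe $J$. Write $a=p(u,J)$ and $\bar a=\E[a\mid c]$, let $b$ be the new bit, and let $\xi=\E[a\mid c,b]-\bar a$. Then
\[
\E\,\xi(b-\bar a)=\E(a-\bar a)(b-\bar a)=\E(a-\bar a)^2\ge\eta^2\;,
\]
so $\E\xi^2\ge\eta^4$. The energy of $G$ grows by at least $\E R^2$, where $R=\E[G(u,u')\mid c,b,c']-d(c,c')$. As $\xi=\E[R\,\mathbf 1_{c'\in J}\mid c,b]$, we have $\E R^2\ge\eta^4$. So we stop after at most $2\eta^{-4}$ probes. For a suitable $K=2^{O(\eps^{-4})}$, Lemma~\ref{lem:transfer} gives~\eqref{eq:transfer}.

By convexity, \eqref{eq:weak} implies that for every $\psi:\Gamma\to[-1,1]$,
\begin{equation}\label{eq:weak2}
\E\Big|\sum_j\psi(j)\big(p(u,j)-\E[p(u,j)\mid c]\big)\Big|\le2\eta\;.
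\end{equation}
Couple $c\sim\mu^G$ and $\tilde c\sim\mu^H$ so that $\Pr[c\ne\tilde c]\le\eta/2$. Then independently choose a vertex $u$ of $G$ conditioned on having colour $c$, and a vertex $v$ of $H$ conditioned on having colour $\tilde c$. Both vertices are uniform, so $n$ times their joint distribution is a doubly stochastic matrix $S$.

Let $f$ and $g$ be $[-1,1]$-valued functions on $V(G)$ and $V(H)$. Put $\bar f(i)=\E[f(u)\mid c=i]$ and $\bar g(j)=\E[g(v)\mid\tilde c=j]$, with value $0$ for colours of probability zero. For an independent uniform vertex $x$ of $G$,
\begin{align*}
n^{-2}f^{\mathsf T}GSg=\E f(x)G(x,u)\bar g(\tilde c)&=\E f(x)\sum_jp^G(x,j)\bar g(j)\pm\eta\\
&=\sum_{i,j}\bar f(i)w^G(i,j)\bar g(j)\pm3\eta\;,
\end{align*}
where we first replaced $\tilde c$ by $c$ and then used~\eqref{eq:weak2}. Symmetrically, $n^{-2}f^{\mathsf T}SHg=\sum_{i,j}\bar f(i)w^H(i,j)\bar g(j)\pm3\eta$. By~\eqref{eq:transfer} we get $\|GS-SH\|\le7\eta$.
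\end{proof}

\subsection{Making degrees exact}
\begin{fact}\label{fact:repair}
Consider a bipartite graph with two sides of size $N$ and an integer $0\le d\le N$. Let $\Delta=\sum_v|\deg(v)-d|$. Then the graph can be made $d$-regular by at most $3\Delta$ edge changes.
\end{fact}
\begin{proof}
At most $\Delta/2$ changes make the number of edges $dN$, after which the sum of the deviations is at most $2\Delta$. While the graph is not regular, one side contains $x$ and $x'$ with $\deg(x)>d>\deg(x')$. Choose a neighbour $y$ of $x$ which is not adjacent to $x'$, and replace $xy$ by $x'y$. These two changes decrease the sum by two.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $\eta=\eps/44$. We probe $G$ and $H$ simultaneously in rounds. Suppose that a round starts with a set $\Gamma$ of $m$ colours. For each $j\in\Gamma$ we probe, $\lceil m/\eta^2\rceil$ times, the set of current colours which begin with $j$. Among the first $\lceil2\eta^{-2}\rceil$ rounds there is one in which the sum of the two energies grows by at most $\eta^2$. Consider the colourings at the start of this round. They arise from $\tower(O(\eps^{-2}))$ probes. So if $K=\tower(O(\eps^{-2}))$ is large enough, Lemma~\ref{lem:transfer} gives~\eqref{eq:transfer}.

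Put $\rho(u,j)=p(u,j)/\mu(j)\in[0,1]$. We claim that in both graphs
\begin{equation}\label{eq:L1}
\E|\rho(u,c')-d(c,c')|\le3\eta\;.
\end{equation}
Let $c^+$ be the colour of $u$ at the end of the round, and let $\hat p(j)$ be the average of the bits which the round produced for $j$. Then
\[
\E\Big|\frac{\hat p(c')}{\mu(c')}-\rho(u,c')\Big|\le\sum_j\E|\hat p(j)-p(u,j)|\le\E\sum_j\sqrt{p(u,j)\eta^2/m}\le\eta\;.
\]
Let $R=\E[\rho(u,c')\mid c^+,c']=\E[G(u,u')\mid c^+,c']$. Since $\hat p(c')/\mu(c')$ is a function of $(c^+,c')$, conditioning in the last display gives $\E|R-\rho(u,c')|\le2\eta$. Moreover $\E(R-d(c,c'))^2$ is at most the increase of the energy, so $\E|R-d(c,c')|\le\eta$. This proves~\eqref{eq:L1}.

Let $D=d^G$. By~\eqref{eq:transfer} we have $\sum_{i,j}\mu^H(i)\mu^H(j)|d^H(i,j)-D(i,j)|\le3\eta$. Thus in both graphs
\begin{equation}\label{eq:L1common}
\E|\rho(u,c')-D(c,c')|\le6\eta\;.
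\end{equation}
Let $B=\lceil m/\eta\rceil$ and $a_i=\lfloor B\min(\mu^G(i),\mu^H(i))\rfloor$, so that $\sum_ia_i\ge(1-2\eta)B$. Prepare $a_i$ empty cells of each colour $i$. We describe how to modify $G$; the graph $H$ is treated in the same way.

Put each vertex $u$ independently into at most one cell, choosing any given cell of colour $i$ with probability $\varphi_u(i)/(B\mu(i))$. These probabilities sum to at most $1$. For cells $C$ and $C'$ of colours $i$ and $j$, and for a vertex $x$, the expectations of
\[
|C|\;,\qquad\deg(x,C')\qquad\text{and}\qquad\sum_{y\in C}|\rho(y,j)-D(i,j)|
\]
are $\frac nB$, $\frac nB\rho(x,j)$ and $\frac nB\E[|\rho(u,j)-D(i,j)|\mid c=i]$, respectively. By Hoeffding's inequality, for large $n$ there is an outcome in which all these quantities are within $n^{2/3}$ of their expectations. Trim each cell to size $N=\lfloor n/B-n^{2/3}\rfloor$.

For cells $C,C'$ of colours $i,j$ let $d_{CC'}=\lfloor D(i,j)N\rfloor$. Since $a_i/B\le\mu(i)$, inequality~\eqref{eq:L1common} gives
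\[
\sum_{C\ne C'}\;\sum_{x\in C}|\deg(x,C')-d_{CC'}|\le(6\eta+o(1))n^2\;,
\]
where the first sum is over ordered pairs. Use Fact~\ref{fact:repair} to make each pair of distinct cells $d_{CC'}$-regular. Delete the at most $\eta n^2$ edges inside cells, and all edges at the at most $(2\eta+o(1))n$ vertices outside the cells. For large $n$ this takes at most $22\eta n^2$ changes in total.

The cells and the set of leftover vertices now form an equitable partition. Its parameters depend only on $n$, $B$, $D$ and the numbers $a_i$, so they are the same for $G$ and $H$. Hence $\fiso(G,H)\le44\eta=\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sample}}\label{sec:sample}
\subsection{Concentration}
Suppose that a function $Z$ of $s$-subsets of $V$ changes by at most $q/s$ when one element is exchanged. Exposing the elements of a uniform $s$-set $S$ one by one, the Azuma--Hoeffding argument gives
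\begin{equation}\label{eq:azuma}
\E\exp\big(\lambda(Z(S)-\E Z)\big)\le\exp\big(\lambda^2q^2/(2s)\big)\qquad\text{for every real $\lambda$}\;.
\end{equation}
This applies to $\val_f$, since a $q/s$ fraction of the $q$-subsets of $S$ contain a given element. So for $s$ as in the theorem and $C_k$ large, $\val_f(S)$ is within $\eps/2$ of its mean with probability at least $1-\eps$. Restricting an optimal labelling of $V$ shows that $\E\val_f(S)\ge\val_f(V)$. Therefore Theorem~\ref{thm:sample} follows from the next lemma, applied with $\eps/2$.

\begin{lemma}\label{lem:mean}
For every $k$ there is $C'_k$ such that $\E\val_f(S)\le\val_f(V)+\eps$ whenever $\eps\in(0,1)$ and $(2qL/\eps)^{C'_k}\le s\le|V|$.
\end{lemma}

\subsection{Main proof}
\begin{proof}[Proof of Lemma~\ref{lem:mean}]
We use induction on $k$. For $k=0$ a labelling is a single element $\gamma\in\Gamma$. Then $\val_f(S)=\max_\gamma Z_\gamma(S)$, where $Z_\gamma(S)=\E_{Q\subset S}f(Q,\gamma)$ has mean at most $\val_f(V)$ and satisfies~\eqref{eq:azuma}. The usual bound for the maximum of $2^L$ subgaussian variables gives $\E\val_f(S)\le\val_f(V)+q\sqrt{2L/s}$, as required.

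Let $k\ge1$, $\eta=\eps/3$ and $R=\lceil q^kL/\eta^2\rceil$. We may assume that $s\ge2Rq^2/\eta$. For every $s$-set $S$ fix an optimal labelling $c_S$. We call a set \emph{small} if it has at most $k$ elements. Entropies are measured in bits.

\smallskip\noindent\emph{Step 1: The number of vertices to condition on.}
For $0\le m\le Rq$ choose a uniform $s$-set $S$, and then uniform disjoint subsets $E,P\subset S$ with $|E|=k$ and $|P|=m$. Let $\mathcal L(E,P)$ be the list of the labels $c_S(g)$ of all small sets $g\subset E\cup P$ other than $E$. Define
\[
h(m):=\mathrm H\big(c_S(E)\mid E,P,\mathcal L(E,P)\big)\in[0,L]\;.
\]
The function $h$ is nonincreasing. Indeed, a uniform $m$-set can be obtained from a uniform $(m+1)$-set by deleting a random element. Revealing which element was deleted does not change the conditional entropy, and forgetting that element and its labels can only increase it. Hence we can fix $m\in\{0,q,\ldots,(R-1)q\}$ with
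\begin{equation}\label{eq:gap}
h(m)-h(m+q)\le L/R\;.
\end{equation}
For this $m$, let $\kappa(\cdot\mid E,P,\mathcal L)$ be the conditional distribution of $c_S(E)$ in the above experiment. Define it arbitrarily when the condition has probability zero.

\smallskip\noindent\emph{Step 2: The labels of the $k$-sets are nearly independent.}
Choose a uniform $s$-set $S$, and then uniform disjoint subsets $P,Q\subset S$ with $|P|=m$ and $|Q|=q$. List the $k$-subsets of $Q$ as $E_1,\ldots,E_M$ in a uniformly random order. Let $\mathcal D$ consist of $P$, $Q$, this order, and the labels $c_S(g)$ of all small sets $g\subset P\cup Q$ other than $E_1,\ldots,E_M$. Note that $\mathcal D$ determines each $\mathcal L(E_i,P)$.

Given $\mathcal D$, we compare the true distribution of $(c_S(E_i))_{i=1}^M$ with the product of the distributions $\kappa(\cdot\mid E_i,P,\mathcal L(E_i,P))$. Each triple $(S,E_i,P)$ is distributed as in Step~1. By the chain rule, the expected Kullback--Leibler divergence of the true distribution from the product is therefore
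\begin{equation}\label{eq:KL}
\sum_{i=1}^M\Big(h(m)-\mathrm H\big(c_S(E_i)\mid\mathcal D,c_S(E_1),\ldots,c_S(E_{i-1})\big)\Big)\;.
\end{equation}
Fix $i$ and let $P^+=(P\cup Q)\setminus E_i$. The condition in the $i$-th term is determined by $E_i$, $P^+$, $\mathcal L(E_i,P^+)$, the choice of $P$ inside $P^+$, and the order. Given $E_i$ and $P^+$, the last two are independent of $S$. So the entropy in the $i$-th term is at least $h(m+q-k)\ge h(m+q)$. By~\eqref{eq:gap}, the sum~\eqref{eq:KL} is at most $ML/R\le\eta^2$. By the inequalities of Pinsker and Jensen, the expected total variation distance is at most $\eta$.

Let $\tilde c$ be obtained from $c_S|_Q$ by redrawing the labels of $E_1,\ldots,E_M$ from the product distribution. Since $Q$ is a uniform $q$-subset of $S$, we obtain
\begin{equation}\label{eq:redraw}
\E\val_f(S)=\E f(Q,c_S|_Q)\le\E f(Q,\tilde c)+\eta\;.
\end{equation}

\smallskip\noindent\emph{Step 3: Lowering $k$.}
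For each $m$-set $P$ we define a payoff $f_P$ of order $q$ on $V\setminus P$, for labellings of sets with at most $k-1$ elements. A new label is a list of old labels indexed by the small subsets of $P$. So there are at most $2^{L'}$ new labels, where $L'=L(m+1)^k$. If $c'$ is a new labelling, we interpret the entry $c'(e)_g$ as the old label of $e\cup g$, and we ignore it when $e\cup g$ is not small.

Let $E$ be a $k$-set disjoint from $P$. Every small subset of $E\cup P$ other than $E$ has the form $e\cup g$ with $e\subsetneq E$ and $g\subset P$. Thus $c'$ supplies a list $\mathcal L(E,P)$. To \emph{round} $c'$, give each set $e$ with $|e|<k$ the label $c'(e)_\emptyset$, and draw the label of each $k$-set $E$ independently from $\kappa(\cdot\mid E,P,\mathcal L(E,P))$. Let $f_P(Q,c')$ be the expected value of $f(Q,\cdot)$ at the rounding of $c'$.

Setting $c'(e)_g=c_S(e\cup g)$ gives a new labelling of $S\setminus P$ whose rounding on $Q$ is distributed as $\tilde c$. Hence
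\begin{equation}\label{eq:lower-arity}
\E f(Q,\tilde c)\le\E\val_{f_P}(S\setminus P)\;.
\end{equation}
Given $P$, the set $S\setminus P$ is a uniform $(s-m)$-subset of $V\setminus P$. The numbers $m$ and $L'$ are at most $(2qL/\eps)^{O_k(1)}$. So for large $C'_k$ we have $s-m\ge(2qL'/\eta)^{C'_{k-1}}$, and the induction hypothesis gives
\[
\E[\val_{f_P}(S\setminus P)\mid P]\le\val_{f_P}(V\setminus P)+\eta\;.
\]
Rounding an optimal new labelling of $V\setminus P$ shows that $\val_{f_P}(V\setminus P)\le\val_f(V\setminus P)$. Finally, a uniform $q$-subset of $V$ meets $P$ with probability at most $qm/s\le\eta$. Extending a labelling of $V\setminus P$ arbitrarily to $V$ therefore gives $\val_f(V\setminus P)\le\val_f(V)+\eta$. Together with~\eqref{eq:redraw} and~\eqref{eq:lower-arity}, this yields $\E\val_f(S)\le\val_f(V)+3\eta$.
\end{proof}

\end{document}
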